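\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theoremLetter}{Theorem}
\renewcommand{\thetheoremLetter}{\Alph{theoremLetter}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Syn}{\mathrm{Syn}}
\newcommand{\FilSp}{\mathrm{FilSp}}
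\newcommand{\GrSp}{\mathrm{GrSp}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\filmap}{filmap}
\DeclareMathOperator{\grmap}{grmap}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\colim}{colim}

\title{Uniqueness of Synthetic Spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that $\tau$-complete synthetic spectra based on $\F_p$, $\MU$, $\BP$ or Morava E-theory form the only deformation of their special fibre in which the unit lifts and which is nondegenerate to first order. It follows that the mod $2$ Adams spectral sequence, and the Adams--Novikov spectral sequence at any prime, are determined by the $\E_\infty$-structure of the $E_2$-page and the first differential. We also characterise $E$-local spectra in terms of the abelian category of $E_*E$-comodules.
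\end{abstract}

Pstr\k{a}gowski's $\infty$-category $\Syn_R$ of synthetic spectra \cite{Pst} is a deformation with a parameter $\tau$, modelled on the motivic one of Gheorghe--Wang--Xu \cite{GWX}. Its generic fibre is the $\infty$-category of spectra, while its special fibre is built algebraically from $R_*R$-comodules. Throughout, $R$ is one of
\[
\F_p,\qquad \MU,\qquad \BP,\qquad \text{a Morava E-theory $E$ of height $n\geq 1$},
\]
at an arbitrary prime $p$. By the cellularity theorems of Pstr\k{a}gowski, Lawson \cite{Law} and Barkan--van Nigtevecht \cite{BvN}, $\Syn_R$ is then the $\infty$-category of modules over a filtered ring $\Sph_R$. The associated graded of $\Sph_R$ is the $E_2$-page of the $R$-Adams spectral sequence, and all of the topology lies in the way the graded pieces are glued together. One can always glue them trivially. We prove that only one gluing is nondegenerate to first order.

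By an \emph{$R$-deformation} we mean a $\tau$-complete deformation $\D$ with the same special fibre as $\Syn_R$, together with a lift $X$ of the unit comodule (Definition~\ref{def:deformation}). Such a lift always exists if $R$ is connective. Inverting $\tau$ in the endomorphisms of $X$ gives a ring spectrum $S_\D$, with a spectral sequence
\[
\Ext^{s,t}_{R_*R}(R_*,R_*)\Longrightarrow \pi_{t-s}S_\D .
\]
Nothing is assumed about its differentials or its abutment. We write $\alpha_1\in\pi_{2p-3}\Sph$ for the first element of order $p$, so that $\alpha_1=\eta$ when $p=2$.

\begin{theoremLetter}\label{thm:A}
For an $R$-deformation $(\D,X)$, the following are equivalent.
\begin{enumerate}[label=\upshape(\alph*)]
\item There is an equivalence of deformations $\D\simeq(\Syn_R)^\wedge_\tau$ taking $X$ to the unit.
\item The image of $\alpha_1$ in $\pi_*S_\D$ has filtration exactly one (at every prime, if $R=\MU$), and if $R=\F_p$, so does the image of $p$.
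\item The unit $\Sph\to S_\D$ is an $R$-localisation.
\end{enumerate}
If $\D$ is a symmetric monoidal deformation with unit $X$, then the equivalence in \textup{(a)} can be chosen symmetric monoidal.
\end{theoremLetter}
\begin{proof}
See Theorems~\ref{thm:unique} and~\ref{thm:monoidal}.
\end{proof}

The equivalence is not claimed to induce the given identification of special fibres. In the commutative case, condition (b) can be read off from the spectral sequence itself: the first differential forces all the others.

\begin{theoremLetter}\label{thm:B}
Let $R$ be $\F_2$ or $\BP$. Let $B$ be a complete filtered $\E_\infty$-ring with an equivalence of graded $\E_\infty$-rings $\gr B\simeq\gr\Sph_R$. Suppose that the following differential is nonzero in the spectral sequence of $B$:
\[
d_2(h_4)\ \ (R=\F_2),\qquad d_3(\alpha_3)\ \ (R=\BP,\ p=2),\qquad d_{2p-1}(\beta_{p/p})\ \ (R=\BP,\ p>2).
\]
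Then $B$ is equivalent, as a filtered $\E_\infty$-ring, to the completion of $\Sph_R$. In particular, $\colim B$ is $\Sph^\wedge_2$, respectively $\Sph_{(p)}$.
\end{theoremLetter}
\begin{proof}
See Section~\ref{sec:first}.
\end{proof}

The same method characterises the $E$-local category at every prime and height.

\begin{theoremLetter}\label{thm:C}
Let $\C$ be a presentable stable $\infty$-category with a conservative, sum-preserving, adapted homology theory $H$ valued in $E_*E$-comodules, and let $X\in\C$ satisfy $HX\cong E_*$. Suppose that the extension $H(C\alpha_1\otimes X)$ does not split, or that the spectrum $\End(X)$ is $E$-local. Then $-\otimes X$ induces an equivalence $L_E\Sp\simeq\C$.
\end{theoremLetter}
\begin{proof}
See the end of Section~\ref{sec:homology}.
\end{proof}

The closest earlier results are the rigidity theorems of Schwede--Shipley \cite{SS} and Schwede \cite{Sch01,Sch07} for spectra, of Roitzheim \cite{Roi07,Roi08} at height one, and of Balchin--Roitzheim--Williamson \cite{BRW} in the tensor-triangular setting. The idea of testing the action of spectra on a generator by means of $\alpha_1$ comes from \cite{SS,Roi08}. Those theorems start from an equivalence of triangulated homotopy categories, so the stable stems and their Toda brackets are part of the hypothesis. Here they are part of the conclusion. Patchkoria--Pstr\k{a}gowski \cite{PP} give synthetic spectra a universal property, which likewise takes spectra as its input. Some hypothesis on $\alpha_1$ cannot be avoided, as the trivial gluing and Franke's algebraic models \cite{PP,Bar} show. We do not classify the degenerate deformations.

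The main step is a uniqueness theorem for homology theories with values in comodules (Theorem~\ref{thm:homology}). In the complex oriented cases, such a theory induces an endofunctor of the iterated extensions of shifts of the unit comodule. If this functor does not kill $\alpha_1$, then $v_1$-periodicity makes it fully faithful, and the finiteness of the Adams--Novikov $1$-line makes it an equivalence. We then recover a deformation from the operations on its homology theory.

\section{Homology theories}\label{sec:homology}

Write $\A$ for the category of $R_*R$-comodules, $[1]$ for its shift, and $\one=R_*$ for its unit. We abbreviate $\Ext^{s,t}=\Ext^s_\A(\one[t],\one)$ and $q=2p-2$.

\begin{definition}
A \emph{homology theory} on a stable $\infty$-category $\C$ is an additive functor $H\colon\C\to\A$ that sends fibre sequences to exact sequences, with a natural isomorphism $H(\Sigma M)\cong (HM)[1]$.
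\end{definition}

For the rest of this section, $h$ is a homology theory on finite spectra with $h(\Sph)\cong\one$.

\begin{definition}
We say that $h$ \emph{detects} $\theta\in\pi_j\Sph$ if $h(\theta)=0$ and the sequence
\[
0\to\one\to h(C\theta)\to\one[j+1]\to0
\]
does not split. We call $h$ \emph{nondegenerate} if it detects $\alpha_1$ (at every prime, if $R=\MU$) and, if $R=\F_p$, also detects $p$.
\end{definition}

\begin{theorem}\label{thm:homology}
If $h$ is nondegenerate, then there are an autoequivalence $\Theta$ of $\A$ and a natural isomorphism $h\cong\Theta\circ R_*$.
\end{theorem}

We begin with $R=\F_p$. Let $A$ be the Steenrod algebra; at $p=2$, put $\beta=\Sq^1$ and $P^k=\Sq^{2k}$.

\begin{lemma}\label{lem:steenrod}
A graded algebra map $\varphi\colon A\to A$ with $\varphi(\beta)\neq0$ and $\varphi(P^1)\neq0$ is an automorphism.
\end{lemma}
\begin{proof}
Let $A(m)$ be the subalgebra generated by $\beta$ and the $P^{p^i}$ with $i<m$. It is also generated by all elements of degree less than $qp^m$, so $\varphi$ preserves it. We show by induction that $\varphi$ is an automorphism of $A(m)$, the case $m=1$ being the hypothesis.

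Put $g=P^{p^m}$. If $\varphi(g)\notin A(m)$, then $\varphi$ maps the finite algebra $A(m+1)$ onto itself and we are done. Otherwise $\varphi(g)=\varphi(y)$ for some $y\in A(m)$ of the same degree. Milnor's product formula \cite{Mil} gives
\[
[P^{I},\beta]=\sum_{j\geq1}Q_jP^{I-e_j}\quad(p>2),\qquad
[\Sq(I),\beta]=\sum_{j\geq1}Q_j\Sq(I-2e_j)\quad(p=2),
\]
and $\beta=Q_0$ anticommutes with the $Q_j$. Hence $[g,\beta]$ is the Milnor basis element $Q_1P^{p^m-1}$, which lies in $A(m)$, and which occurs in $[b,\beta]$ for no other Milnor basis element $b$. The coefficient of $g$ in $y$ is zero, because $y$ is decomposable and the basis element dual to $g$ is primitive. So $[g-y,\beta]$ is a nonzero element of $A(m)$ killed by $\varphi$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homology} for $R=\F_p$]
After forgetting the coaction, $h$ satisfies the dimension axiom, so it is $H_*(-;\F_p)$. The coaction on $h$ thus amounts to a second action of $A$ on the cohomology of finite spectra, by natural operations compatible with suspension. All such operations are Steenrod operations, so this action is the restriction of the usual one along a graded algebra map $\varphi\colon A\to A$. Nondegeneracy says that $\varphi(\beta)$ and $\varphi(P^1)$ are nonzero. By Lemma~\ref{lem:steenrod}, restriction along $\varphi$ is an autoequivalence of $\A$.
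\end{proof}

Put $R'=\BP$ if $R=E$, and $R'=R$ otherwise. Let $\A'$ be the category of $R'_*R'$-comodules, $L\colon\A'\to\A$ the base change functor, and $\Pc$ the $\infty$-category of finite $R'$-projective spectra. An \emph{exact localisation} is an exact functor with a fully faithful right adjoint. Until the end of the proof of Theorem~\ref{thm:homology}, we assume $R\neq\F_p$ and use the following facts, in which $I_k=(p,v_1,\dots,v_{k-1})$.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} Let $\T_m$ be the category of $v_m$-power torsion $\BP_*\BP$-comodules. For $R=E$, the functor $L$ is an exact localisation with kernel $\T_n$, and $\A$ is equivalent to the category of $E(n)_*E(n)$-comodules. A proper shift-invariant localising subcategory of $\BP_*\BP$-comodules that contains a nonzero finitely presented comodule is one of the $\T_m$. Over $\BP$ or $E(n)$, every nonzero comodule has a nonzero primitive, and every finitely presented comodule has a finite filtration by shifts of the $\one/I_k$. See \cite[Theorems A--D]{HS1}.
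\item\label{F2} For $R=E$, the derived functors of the right adjoint of $L$, evaluated on $LM$, are the \v{C}ech cohomology groups of $M$ with respect to $I_{n+1}$; see \cite{HS2}.
\item\label{F3} In both $\A$ and $\A'$, the primitives of $\one$ are $\pi_0R'$, in degree $0$. The primitives of $\one/p$ are $\F_p[v_1]$, except in $\A$ at height one, where they are $\F_p[v_1^{\pm1}]$. The groups $\Ext^{1,t}$ are finite. If $\delta$ is the connecting map of $\one\xrightarrow{p}\one\to\one/p$, then $\delta(v_1)$ is, up to a unit, the class of the homology of $C\alpha_1$. See \cite[Chapters 4 and 5]{Rav86}, together with \ref{F2} for $n\geq2$ and \cite[Section 8]{Rav84} for $n=1$.
\item\label{F4} The functor $M\mapsto\Hom(R'_*(-),M)$ identifies $\A'$ with the additive sheaves of abelian groups on $\Pc$, where covers are the $R'_*$-surjections. It takes $R'_*Y$ to the sheafification of $[-,Y]$. See \cite[Section 3]{Pst}.
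\end{enumerate}

For $\B=\A$ or $\A'$, let $\V(\B)$ be the full subcategory of finite iterated extensions of the objects $\one[j]$. A spectrum $P\in\Pc$ has free homology with coefficients in $\pi_0R'$, so $R'_*P\in\V(\A')$. It follows that $\V(\B)$ generates $\B$.

\begin{lemma}\label{lem:F}
There is an adjunction $F\colon\A'\rightleftarrows\A\colon G$, commuting with the shift, and a natural map $F(R'_*Y)\to hY$ that is an isomorphism for $Y\in\Pc$. Moreover, $\Ext^1(R'_*P,GJ)=0$ for $P\in\Pc$ and $J\in\A$ injective.
\end{lemma}
\begin{proof}
For $P\in\Pc$, the Atiyah--Hirzebruch spectral sequence for $hP$ collapses, since there are no nonzero maps between different shifts of $\one$. So $hP$ has a natural finite filtration with quotients $H_k(P;\pi_0R')\otimes\one[k]$. If $P'\to P$ is a cover with fibre $P''$, then $P''\to P'\to P$ is short exact on $H_*(-;\pi_0R')$, and therefore on $h$.

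It follows that $GN=\Hom(h(-),N)$ is a sheaf on $\Pc$, hence an object of $\A'$ by \ref{F4}. The functor $G$ commutes with the shift and has a left adjoint $F$ with $F(R'_*P)=hP$. Sheafifying $[-,Y]\to\Hom(h(-),hY)$ gives a map $R'_*Y\to GhY$, whose adjoint is the required natural map.

Consider an extension $GJ\to N\to R'_*P$. For some cover $P'\to P$, the map $R'_*P'\to R'_*P$ lifts to $N$. On the fibre $P''$, this lift is a map $R'_*P''\to GJ$, or equivalently a map $hP''\to J$. The latter extends to $hP'$. Subtracting the extension from the lift, we get a map that factors through $R'_*P$ and splits $N$.
\end{proof}

Call $M\in\A'$ \emph{acyclic} if $\Ext^1(M,GJ)=0$ for all injective $J$. Acyclic objects are closed under shifts and extensions, so they include $\V(\A')$. For a short exact sequence $M_1\to M_2\to M_3$, the long exact sequence of $\Ext^*(-,GJ)$ shows two things. If $M_3$ is acyclic, then $FM_1\to FM_2$ is injective. If this map is injective and $M_2$ is acyclic, then $M_3$ is acyclic.

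We have $F(\one)=\one$ and $F(\one/p)=\one/p$, and $F$ commutes with $\delta$. By \ref{F3}, it sends the self-map $v_1$ of $\one/p$ to $cv_1$ for some $c\in\F_p$. Hence
\begin{equation}\label{eq:alpha}
F(\delta(v_1^k))=c^k\,\delta(v_1^k).
\end{equation}
Taking $k=1$, we see that $h$ detects $\alpha_1$ if and only if $c\neq0$.

\begin{lemma}\label{lem:localisation}
If $h$ is nondegenerate, then $F$ is an exact localisation.
\end{lemma}
\begin{proof}
We first choose $\B\in\{\A',\A\}$ such that $F$ factors through $\B$ and base change $\V(\B)\to\V(\A)$ is an equivalence. If $R$ is $\MU$ or $\BP$, there is nothing to do.

If $n\geq2$, take $\B=\A'$. The sequence $p,v_1,v_2$ in $I_{n+1}$ is regular on each $V\in\V(\A')$, so the \v{C}ech cohomology of $V$ is $V$ in degree $0$ and vanishes in degree $1$. By \ref{F2}, $L$ is bijective on $\Hom$ and $\Ext^1$ between objects of $\V(\A')$, which gives the claim.

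If $n=1$, take $\B=\A$; we must show that $F$ factors through $L$. As $F(p)$ is injective and $F(v_1)=cv_1$ is invertible, the objects $\one/I_1$ and $\one/I_2$ are acyclic and $F(\one/I_2)=0$. Then $F(\one/I_k)=0$ for all $k\geq2$, so by induction every $\one/I_k$ is acyclic. By \ref{F1}, every finitely presented comodule is acyclic. Since $\A'$ is locally coherent, $F$ is exact. Its kernel contains $\one/I_2$ but not $\one/I_1$, so it is $\T_1$. Thus $F$ descends to an exact, colimit-preserving endofunctor of $\A$, for which \eqref{eq:alpha} holds for all $k\in\Z$.

It now suffices to show that the resulting functor $F\colon\B\to\A$ is an exact localisation. It restricts to an exact functor $\V(\B)\to\V(\A)$, and is bijective on maps between shifts of $\one$. By \ref{F3}, every element of prime order in the finite group $\Ext^1_\B(\one[t],\one)$ is a multiple of some $\delta(v_1^k)$ with $k\neq0$, and these classes are nonzero in $\A$. So by \eqref{eq:alpha}, $F$ is injective on this group. By the five lemma and induction on the number of extensions, $F$ is bijective on $\Hom$ and injective on $\Ext^1$ between any two objects of $\V(\B)$.

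The \emph{weights} of an object $V$ of $\V(\B)$ or $\V(\A)$ are the integers $j$ for which $\one[j]$ occurs in it, counted with multiplicity. They are well defined, since the multiplicity of $j$ is the rank of $\Hom(\one[j],V)$. The groups $\Ext^1(\one[j],V)$ are finite, so there are only finitely many isomorphism classes with given weights. Their number is the same in $\V(\B)$ and $\V(\A)$, by the choice of $\B$. The functor $F$ preserves weights and is injective on isomorphism classes. It is therefore an equivalence $\V(\B)\simeq\V(\A)$.

By the Gabriel--Popescu theorem \cite{Kuh}, the colimit-preserving functor $a$ from additive presheaves on $\V(\B)$ to $\B$ is an exact localisation; let $y$ be its right adjoint. By the same theorem for $\V(\A)$, the composite $Fa$ is also an exact localisation. So $F\cong Fay$ is left exact. Its right adjoint becomes fully faithful after composition with $y$, and is therefore fully faithful.
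\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homology} for $R\neq\F_p$]
We show that the kernel $\T$ of $F\colon\A'\to\A$ is that of $L$. Suppose first that $R'=\BP$. If $\T\neq0$, then by \ref{F1} it contains $\one/I$ for a proper invariant ideal $I$. This is a filtered colimit of comodules $\one/I'$ with $I'$ finitely generated. The $F(\one/I')$ are quotients of $\one$ with colimit zero, so one of them vanishes. By \ref{F1}, $\T$ is therefore either zero or some $\T_m$. The quotient $\A'/\T_m$ has exactly $m+2$ shift-invariant localising subcategories, while $\A'$ has infinitely many. Since $\A'/\T\simeq\A$, we conclude that $\T=\ker L$.

If $R=\MU$, then $F$ restricts to an exact localisation from the category of $p$-local comodules to itself, for each $p$. The previous paragraph shows that $\T$ has no nonzero $p$-local object. As $\T$ is closed under $p$-localisation, it is zero.

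Thus $F\cong\Theta L$ for an autoequivalence $\Theta$. The map $\Theta(R_*Y)\to hY$ of Lemma~\ref{lem:F} is now a map of homological functors. It is an isomorphism on spheres, hence on all finite spectra.
\end{proof}

For Morava E-theory, a bound on the height already forces nondegeneracy.

\begin{proposition}\label{prop:height}
Let $R=E$. If $h$ vanishes on $E$-acyclic finite spectra, then $h$ is nondegenerate.
\end{proposition}
\begin{proof}
We work with $E(n)_*E(n)$-comodules. By \ref{F1}, the support of a nonzero finitely generated comodule $M$ is $V(I_m)$ for some $m\leq n$, which we call its type.

We claim that if $M$ has type $m$ with $1\leq m<n$, and $f$ is a self-map of positive degree, then $\coker f$ is nonzero of type at most $m+1$. Let $N$ be the quotient of $M/I_mM$ by its $v_m$-power torsion. By \ref{F1}, $v_m^{-1}N$ is free of positive rank over $v_m^{-1}E(n)_*/I_m$. The determinant of $f$ on it is a primitive of positive degree, so it is an $\F_p$-multiple of a positive power of $v_m$. The localisation of $E(n)_*/I_m$ at $I_{m+1}$ is a discrete valuation ring with uniformiser $v_m$, over which $N$ becomes free. The determinant is not a unit there, so $I_{m+1}$ is in the support of $\coker f$, as claimed.

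Let $W_2$ be the cofibre of the Adams self-map of $\Sph/p$. For $k\geq2$, let $W_{k+1}$ be the cofibre of a $v_k$-self-map of $W_k$, which exists by \cite{HoSm}. Suppose that $c=0$. The map of Lemma~\ref{lem:F} is an isomorphism on suspensions of $\Sph/p$, so $h$ kills the Adams self-map, and $hW_2$ has type $1$. By the claim, $hW_{k+1}$ is nonzero of type at most $k$ for all $1\leq k\leq n$. But $W_{n+1}$ is $E$-acyclic.
\end{proof}

\begin{definition}[\cite{PP}]
Let $H\colon\C\to\A$ be a homology theory and $J\in\A$ an injective. An \emph{injective lift} of $J$ is an object $\tilde J$ with an isomorphism $H\tilde J\cong J$ such that $[M,\tilde J]\to\Hom(HM,J)$ is bijective for all $M$. We call $H$ \emph{adapted} if every injective has such a lift.
\end{definition}

The homology theory $R_*$ on spectra is adapted; see \cite{Dev,PP}.

\begin{lemma}\label{lem:injective}
Let $H\colon\C\to\A$ be a homology theory and $X\in\C$. Suppose that $H(-\otimes X)\cong\Theta R_*$ on finite spectra, for an autoequivalence $\Theta$. If $\tilde J$ is an injective lift of $J$, then the spectrum $K=\map_\C(X,\tilde J)$ is an injective lift of $\Theta^{-1}J$, and $\End_\C(\tilde J)\to\End_{\Sp}(K)$ is an equivalence.
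\end{lemma}
\begin{proof}
For finite $Y$, we have natural isomorphisms
\[
[Y,K]\cong[Y\otimes X,\tilde J]\cong\Hom(R_*Y,\Theta^{-1}J).
\]
Passing to the colimit over the finite spectra mapping to $K$ gives a map $R_*K\to\Theta^{-1}J$, natural in $\tilde J$. It classifies a map from $K$ to the injective lift of $\Theta^{-1}J$, and this is an equivalence by the displayed formula. By naturality, the map $[\tilde J,\Sigma^k\tilde J]\to[K,\Sigma^kK]$ is identified with the effect of $\Theta^{-1}$ on $\Hom(J,J[k])$, so it is bijective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $\Phi=-\otimes X\colon\Sp\to\C$, with right adjoint $\Psi$. If $\End(X)$ is $E$-local and $W$ is finite and $E$-acyclic, then $\End(\Phi W)\simeq\map(W\otimes DW,\End X)=0$, so $\Phi W=0$. By Proposition~\ref{prop:height}, $H\Phi$ is nondegenerate under either hypothesis. Theorem~\ref{thm:homology} gives $\Theta E_*\cong H\Phi$ on finite spectra. This extends to a natural map on all spectra, which is an isomorphism because both sides are homological and preserve sums. As $H$ is conservative, $\Phi$ factors through $L_E\Sp$.

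By Lemma~\ref{lem:injective}, the counit $\Phi\Psi\tilde J\to\tilde J$ is an isomorphism on $H$, and so an equivalence. Hence the unit is an equivalence on all injective lifts in $L_E\Sp$. These include the $E$-modules whose homotopy is injective over $E_*$. The ring $E_*$ has finite global dimension, and by Hopkins--Ravenel \cite[Chapter 8]{Rav92}, $L_E\Sph$ lies in the thick ideal generated by $E$. So there is an $N$ such that every $E$-local spectrum is a retract of an $N$-fold extension of injective lifts. It follows that $\Phi$ is fully faithful on $L_E\Sp$. It also follows that any composite of $N$ maps in its image, each zero on $H$, is null.

Let $M\in\C$, and choose an Adams tower $M=M^0\leftarrow M^1\leftarrow\cdots$: its maps are zero on $H$ and their cofibres are injective lifts. Each $M^s/M^t$ with $t>s$ lies in the image of $\Phi$, and its homology is an extension of $HM^t[1]$ by $HM^s$. Hence $M^{s+2}/M^{t+2}\to M^s/M^t$ is zero on $H$, and $M^{s+2N}/M^{t+2N}\to M^s/M^t$ is null. Put $W^s=\lim_tM^s/M^t$. By the Milnor sequence, $W^{s+4N}\to W^s$ is null. So $W^0$ is a retract of $W^0/W^{4N}\simeq M^0/M^{4N}$, and lies in the image of $\Phi$. Finally, the cofibre of $M^s\to W^s$ is independent of $s$, while the towers $HM^s$ and $HW^s$ are pro-zero. This cofibre therefore has no homology, and $M\simeq W^0$.
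\end{proof}

\section{Deformations of comodules}

For a filtered spectrum $Y\colon\Z^\op\to\Sp$, we put $Y(k)^j=Y^{j+k}$, so that the structure maps give $\tau\colon Y(1)\to Y$. Modules over $C\tau$ in $\FilSp$ are graded spectra. As in \cite{Bar,BvN}, we use the word \emph{deformation} for a presentable $\FilSp$-module $\D$. Its \emph{special fibre} is the $\GrSp$-module $\D/\tau=\Mod_{C\tau}(\D)$, and we write $i_*$ for the right adjoint of $M\mapsto M/\tau$. We call $\D$ \emph{complete} if $M/\tau=0$ implies $M=0$. In that case the filtered spectra
\[
\filmap(M,N)^k=\map(M,N(k))
\]
are complete, with associated graded the graded mapping spectra $\grmap(M/\tau,N/\tau)$.

We use the following facts about $\Syn_R$, its $\tau$-completion $\Syn_R^\wedge$, and the filtered ring $\Sph_R=\filmap(\nu\Sph,\nu\Sph)$. Here $\Wh$ denotes the Whitehead filtration.

\begin{enumerate}[label=(S\arabic*)]
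\item\label{S1} $\Syn_R$ is a commutative $\FilSp$-algebra. For a spectrum $Y$, the comparison map $\Sigma\nu\Omega Y\to\nu Y$ is $\tau$, and $\nu Y/\tau\cong R_*Y$. See \cite[Section 4]{Pst} and \cite[Section 2]{BvN}.
\item\label{S2} $\Syn_R/\tau$ has a t-structure with heart $\A$. For $M,N\in\A$, we have $N(1)\simeq\Sigma N[-1]$ and $\pi_{-s}\map(M,N)=\Ext^s_\A(M,N)$. See \cite[Theorem 4.54]{Pst}.
\item\label{S3} The unit of $\Syn_R$ is compact, and the bigraded spheres generate. See \cite[Theorem 1.1]{Law} and \cite[Theorem A]{BvN}.
\item\label{S4} The completion of $\Sph_R$ is $\Tot\Wh(R^{\otimes[\bullet]})$; see \cite[Section 2]{BvN}. Its colimit is thus the $R$-nilpotent completion of $\Sph$, which for our $R$ is $L_R\Sph$.
\end{enumerate}

\begin{definition}\label{def:deformation}
An \emph{$R$-deformation} is a complete deformation $\D$, with an equivalence of $\GrSp$-modules $\D/\tau\simeq\Syn_R/\tau$ and an object $X$ such that $X/\tau\cong\one$. We put $B=\filmap(X,X)$ and $S_\D=\colim B$.
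\end{definition}

By \ref{S2}, $\pi_j\gr^kB=\Ext^{k-j,k}$. A class in $\pi_jS_\D\cong\pi_jB^j$ has \emph{filtration at least $s$} if it lifts to $\pi_jB^{j+s}$. If $R$ is connective, then $\gr^kB$ has finite homotopy groups for $k\geq1$, so $\pi_jB^k=\lim_l\pi_j(B^k/B^l)$. In particular, $\pi_jB^k$ vanishes, or has no $p$-torsion, if this holds for $\Ext^{l-j,l}$ for all $l\geq k$. We use this without further comment.

\begin{theorem}\label{thm:unique}
Conditions \textup{(a)}, \textup{(b)} and \textup{(c)} of Theorem~\ref{thm:A} are equivalent.
\end{theorem}

To apply Section~\ref{sec:homology}, we need a homology theory. Call $M\in\D$ \emph{flat} if $M/\tau\in\A$; these objects play the role of the periodic objects of \cite{PV}. Let $\C\subseteq\D$ be the full subcategory of flat objects, and put $HM=M/\tau$.

The multiplication $C\tau\otimes C\tau\to C\tau$ has fibre $\Sigma C\tau(1)$, so the counit $(i_*Q)/\tau\to Q$ has fibre $\Sigma Q(1)$. Given $g\colon M/\tau\to Q$ in $\D/\tau$, let $M_g$ be the fibre of the adjoint map $M\to i_*Q$. The octahedral axiom gives a fibre sequence
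\begin{equation}\label{eq:modify}
Q(1)\to M_g/\tau\to\fib(g),
\end{equation}
in which the second map is a map over $M/\tau$.

\begin{proposition}\label{prop:flat}
\leavevmode
\begin{enumerate}[label=\upshape(\arabic*)]
\item $\C$ is stable and $H$ is a homology theory. A fibre sequence in $\C$ that is short exact on $H$ is a fibre sequence in $\D$.
\item There is a natural equivalence $\map_\C(M,N)\simeq\colim\filmap(M,N)$.
\item The homology theory $h=H(-\otimes X)$, with the tensor formed in $\C$, detects $\theta$ if and only if the image of $\theta$ in $\pi_*S_\D$ has filtration exactly one.
\item For $\D=\Syn_R^\wedge$, we have $h\cong R_*$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $f$ be a map in $\C$, with fibre $Z$ in $\D$, and let $g\colon Z/\tau\to\Sigma^{-1}\coker Hf$ be the truncation. By \eqref{eq:modify}, $Z_g/\tau$ is an extension of $\ker Hf$ by $(\coker Hf)[-1]$, so $Z_g$ is flat. The space of maps from a flat object to $i_*\Sigma^{-1}\coker Hf$ is contractible. So $Z_g$ is the fibre of $f$ in $\C$, and $Z_g=Z$ if $Hf$ is surjective. The additive $\infty$-category $\C$ thus has finite limits, and $H$ sends fibre sequences to exact sequences. Taking $f\colon0\to N$ gives $\Omega_\C N=\Sigma^{-1}N(1)$. This is an autoequivalence of $\C$, which $H$ takes to $[-1]$.

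(2) The spectrum $\gr^k\filmap(M,N)$ is $k$-truncated, so $\Omega^\infty\colim\filmap(M,N)\simeq\Map(M,N)$. The functor $\colim\filmap(M,-)$ on $\C$ is reduced and preserves loops, since it inverts $\tau$. It is therefore exact \cite[Section 1.4.2]{HA}, and so it is the mapping spectrum functor.

(3) A map $f\colon M\to N$ in $\C$ with $Hf=0$ lifts uniquely along $\tau$ to $\tilde f\colon M\to N(1)$. Write
\[
e(f)\in\Ext^1(HM[1],HN)
\]
for the reduction of $\tilde f$. The cofibre $Z$ of $\tilde f(-1)$ in $\D$ is flat, and $N\to Z\to\Sigma M(-1)$ is a fibre sequence in $\C$ with connecting map $\pm f$. So $Z$ is the cofibre of $f$ in $\C$, and the extension $HZ$ is classified by $\pm e(f)$. For $f=\theta\otimes X$, the condition $Hf=0$ says that $\theta$ has filtration at least one, and $e(f)=0$ says that it has filtration at least two.

(4) By \ref{S1}, the completion of $\nu$ is a reduced functor $\Sp\to\C$ that preserves loops. It is therefore exact, and agrees with $-\otimes X$ on finite spectra.
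\end{proof}

The next lemma is a form of the Toda and Goerss--Hopkins obstruction theories; compare \cite{PV}. Its proof does not use $X$. It applies to $N=\one$ when $R$ is connective, which is why $X$ always exists in that case.

\begin{lemma}\label{lem:lift}
Let $N\in\A$ satisfy $\Ext^{k+2}(N[k],N)=0$ for all $k\geq1$. Then $N\cong H\tilde N$ for a flat object $\tilde N$. If $N$ is injective, then $\tilde N$ is an injective lift, and $\filmap(M,\tilde N)\simeq\Wh\map_\C(M,\tilde N)$ for all flat $M$.
\end{lemma}
\begin{proof}
We construct a tower of objects $M_k$ with fibre sequences $\Sigma N(k)\to M_k/\tau\to N$, starting from $M_1=i_*N$. The $k$th sequence splits by hypothesis. Choose a retraction $g\colon M_k/\tau\to\Sigma N(k)$, and put $M_{k+1}=(M_k)_g$. Then \eqref{eq:modify} gives the next sequence, and shows that $M_{k+1}/\tau\to M_k/\tau$ factors through $\fib(g)\simeq N$. So the tower $M_k/\tau$ is pro-constant with value $N$, and we take $\tilde N=\lim M_k$.

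If $N$ is injective, then $\gr^k\filmap(M,\tilde N)$ is concentrated in degree $k$. A complete filtered spectrum with this property is the Whitehead filtration of its colimit. In particular, $[M,\tilde N]=\Hom(HM,N)$.
\end{proof}

\begin{proposition}\label{prop:centraliser}
Let $J$ be the product of the terms of an injective resolution of $\one$, and put $K=\map_\C(X,\tilde J)$. Then there is an equivalence of filtered $\E_1$-rings
\[
B^\op\simeq\filmap_{\Wh\End_\C(\tilde J)}(\Wh K,\Wh K).
\]
Moreover, $\D$ is equivalent to the deformation of complete right $B$-modules, with $X$ corresponding to $B$.
\end{proposition}
\begin{proof}
Put $\Lambda=\filmap(\tilde J,\tilde J)$ and $N=\filmap(X,\tilde J)$. By Lemma~\ref{lem:lift}, these are the connective covers of their colimits in the diagonal t-structure. So $\Lambda\simeq\Wh\End_\C(\tilde J)$ as a ring, and $N\simeq\Wh K$ as a module over it. The right action of $B$ gives a map of complete filtered rings $B^\op\to\filmap_\Lambda(N,N)$. Writing $T=\grmap(-,J)$, its associated graded is the case $Q=\one$ of the natural map
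\[
\gamma_Q\colon\grmap(\one,Q)\to\grmap_{\gr\Lambda}(TQ,T\one),\qquad Q\in\D/\tau.
\]
This is an equivalence for $Q=J$, and hence for each term of the resolution. If $Q^s$ is the $s$th cosyzygy, it follows that $\fib(\gamma_\one)\simeq\Sigma^{-s}\fib(\gamma_{Q^s})$. For every $Q\in\A$, the weight $k$ part of $TQ$ is concentrated in degree $k$; this includes $\gr\Lambda=TJ$. So the source and target of $\gamma_{Q^s}$ are $k$-truncated in weight $k$. Letting $s$ grow shows that $\fib(\gamma_\one)=0$.

For the last claim, consider the $\FilSp$-linear functor $-\otimes_BX$, with right adjoint $\filmap(X,-)$. It is an equivalence on special fibres, because the shifts of $\one$ are compact generators by \ref{S3}. The unit and counit are thus equivalences modulo $\tau$, and hence equivalences on complete objects.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Assume (b). By Proposition~\ref{prop:flat} and Theorem~\ref{thm:homology}, we have $h\cong\Theta R_*$. Take $J$ and $K$ as in Proposition~\ref{prop:centraliser}. By Lemma~\ref{lem:injective}, $K$ is the injective lift of $\Theta^{-1}J$ in spectra, and
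\[
B^\op\simeq\filmap_{\Wh\End_{\Sp}(K)}(\Wh K,\Wh K).
\]
Since $\Theta\one\cong\one$, the comodule $\Theta^{-1}J$ is also the product of the terms of an injective resolution of $\one$. We may therefore repeat the argument in $\Syn_R^\wedge$, using $\Theta^{-1}J$ and the identity autoequivalence. This gives the same formula, with the same spectrum $K$, for the completion of $\Sph_R$. So the two filtered rings are equivalent, and (a) follows from Proposition~\ref{prop:centraliser}.

By \ref{S4}, (a) implies (c). Assume (c). If $R=E$, then $\End_\C(X)=S_\D$ is $E$-local. As in the proof of Theorem~\ref{thm:C}, $h$ vanishes on $E$-acyclic finite spectra, and Proposition~\ref{prop:height} gives (b). If $R$ is connective, then $\alpha_1$ is nonzero in $\pi_*S_\D$. It has filtration one, since that is the only filtration in which the $E_2$-page has $p$-torsion in this stem. Finally, if $R=\F_p$, then the ideal of positive filtration in $\pi_0S_\D=\Z_p$ is $(p)$. It surjects onto $\Ext^{1,1}\neq0$, because $\pi_{-1}B^2=0$. So $p$ has filtration exactly one.
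\end{proof}

For the monoidal statement, the identification of special fibres need not be monoidal.

\begin{theorem}\label{thm:monoidal}
Let $(\D,X)$ satisfy the conditions of Theorem~\ref{thm:A}. Suppose that $\D$ is a commutative $\FilSp$-algebra with unit $X$. Then $\D\simeq\Syn_R^\wedge$ as commutative $\FilSp$-algebras.
\end{theorem}
\begin{proof}
The filtered ring $B$ is now $\E_\infty$, and $\D$ is the completion of $\Mod_B(\FilSp)$ as a commutative $\FilSp$-algebra. Let $\mathcal E\subseteq\Mod_B(\FilSp)$ consist of the finite iterated extensions of the modules $\Sigma^kB(-k)$. It is closed under tensor products, and its objects are compact, complete and flat. By Proposition~\ref{prop:flat}(2), the symmetric monoidal functor $\colim\colon\Mod_B(\FilSp)\to\Mod(S_\D)$ is fully faithful on $\mathcal E$.

For $P\in\Pc$, a minimal cell structure ($p$-local if $R$ is) shows that $P\otimes X\in\C$ lies in $\mathcal E$, by Proposition~\ref{prop:flat}(1). Its colimit is $P\otimes S_\D$. So $P\mapsto P\otimes X$ is a symmetric monoidal functor $\Pc\to\mathcal E$. It is additive, and takes $R'_*$-exact cofibre sequences to cofibre sequences. By the description of spherical sheaves and their Day convolution in \cite[Section 2]{Pst}, it extends to a symmetric monoidal left adjoint
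\[
\Phi\colon\Syn_{R'}\to\Mod_B(\FilSp),\qquad\text{with}\quad\colim\circ\,\Phi\simeq S_\D\otimes\tau^{-1}(-).
\]

We check that $\Phi$ is a map of $\FilSp$-algebras. For this we must compare the symmetric monoidal functors $k\mapsto\Phi(\nu\Sph(k))$ and $k\mapsto B(k)$ on $\Z^\op$. Both lift the constant functor at $S_\D$, and they agree on objects. The operad $\Z^\op$ has an operation $(k_1,\dots,k_r)\to l$ only if $k=\sum k_i\geq l$. In that case $\Map(B(k),B(l))\to\Map(S_\D,S_\D)$ is an equivalence. A lift with prescribed objects is therefore unique, and the two functors agree.

Completing gives a map of commutative $\FilSp$-algebras $\Phi_\D\colon\Syn_{R'}\to\D$. Its underlying functor depends only on the deformation $\D$ and the object $X$. By Theorem~\ref{thm:unique}, it is thus identified, as a functor, with the canonical functor $\Syn_{R'}\to\Syn_R^\wedge$. The latter has a fully faithful right adjoint. This is clear if $R'=R$. If $R=E$, it can be checked modulo $\tau$, where it is Hovey's theorem that the stable category of $E(n)_*E(n)$-comodules is a localisation of that of $\BP_*\BP$-comodules \cite{Hov}. Thus $\D$ and $\Syn_R^\wedge$ are symmetric monoidal localisations of $\Syn_{R'}$ at the same class of maps, so they are equivalent under $\Syn_{R'}$.
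\end{proof}

\begin{corollary}
Let $\D$ be a deformation generated by the shifts of a compact object $X$, with $\colim\filmap(X,X)\simeq\Sph$. If the completion of $(\D,X)$ is an $R$-deformation satisfying \textup{(b)}, then $\D\simeq\Syn_R$.
\end{corollary}
\begin{proof}
The ring $B=\filmap(X,X)$ is the pullback of $B^\wedge\to\colim B^\wedge\leftarrow\Sph$, where the last two rings are constant and the second map is the unit. The same holds for $\Sph_R$, so $B\simeq\Sph_R$ by Theorem~\ref{thm:unique}. By the filtered Schwede--Shipley theorem \cite[Section 2]{BvN} and \ref{S3}, both deformations consist of the modules over this ring.
\end{proof}

\section{The first differential}\label{sec:first}

Let $R$ be $\F_2$ or $\BP$, and let $B$ be a complete filtered $\E_\infty$-ring with an equivalence $\gr B\simeq\gr\Sph_R$ of graded $\E_\infty$-rings. By \ref{S3}, complete $B$-modules form a symmetric monoidal $R$-deformation. To prove Theorem~\ref{thm:B}, it therefore suffices to verify condition (b). We keep the notation $\C$, $H$ and $e$ of Proposition~\ref{prop:flat}, and write $\partial\colon\pi_j\gr^kB\to\pi_{j-1}B^{k+1}$ for the connecting map.

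The Adams and Toda differentials are classically derived from the attaching maps of the extended powers $D_pY=(Y^{\otimes p})_{h\Sigma_p}$; see \cite{Tod,BMMS}. We run this derivation in $B$ and read it backwards. For $y\colon Y\to B^k$, write $P(y)\colon D_pY\to B^{pk}$ for the map given by multiplication. If $\theta\in\pi_j\Sph$ vanishes in the discrete ring $\gr^0B$, then the nullhomotopy is unique, and determines a lift $\tilde\theta\in\pi_jB^1$.

\begin{lemma}\label{lem:power}
Let $\theta$ be as above, let $\bar y\colon Y\to\gr^k\Sph_R$ be a map, and let $\iota\in\pi_mD_pY$ satisfy $\theta\iota=0$. Then there is a class $w\in\pi_{m+j+1}\gr^{pk}\Sph_R$, independent of $B$, such that
\[
\partial w=\pm\,\tilde\theta\cdot P(y)_*\iota
\]
for every lift $y\colon Y\to B^k$ of $\bar y$.
\end{lemma}
\begin{proof}
Put $z=P(y)_*\iota$. Its image $\bar z$ in $\gr^{pk}B$ is determined by $\bar y$ and the $\E_\infty$-structure of $\gr B$. There are two nullhomotopies of $\theta\bar z$. The first is the product of $\bar z$ with the nullhomotopy of $\theta$ in $\gr^0B$, and the second comes from a fixed nullhomotopy of $\theta\iota$. Their difference $w$ depends only on $\bar y$ and $\gr B$. The first one defines the lift $\tilde\theta z$ of $\theta z$ to $B^{pk+1}$. The second one lifts to a nullhomotopy of $\theta z$ in $B^{pk}$, so it defines the lift zero. These two lifts differ by $\pm\partial w$.
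\end{proof}

At the prime $2$ we also use the Moore spectrum, in the spirit of \cite{Sch01}. In the next lemma, suspensions are formed in $\C$.

\begin{lemma}\label{lem:two}
Let $p=2$, and suppose that $\eta$ does not have filtration exactly one. If $R=\BP$, then $\alpha_3$ is a permanent cycle. If $R=\F_2$, then $2$ does not have filtration exactly one.
\end{lemma}
\begin{proof}
The $1$-stem of the $E_2$-page is $\Ext^{1,2}=\Z/2$, and its generator is a permanent cycle. For $\BP$ there is no possible target. For $\F_2$, a differential $d_rh_1=h_0^{r+1}$ would contradict $h_0h_1=0$. So $\pi_1S_\D=\Z/2$ is generated by a class $x$ with $e(x)\neq0$, and $\eta$ maps to zero.

Let $M=\Sph/2\otimes X$, with inclusion $i\colon X\to M$ and projection $j\colon M\to\Sigma X$. Twice the identity of $M$ is $i\eta j=0$. As $2x=0$, there is therefore a map $f\colon\Sigma^2M\to M$ with $jfi=x$.

Let $R=\BP$. Then $HM=\one/2$, and $e(jg)=\delta(Hg)$ for any $g\colon\Sigma^tX\to M$. Since $e(x)\neq0$, we have $Hf=v_1$. So $\alpha_3=\delta(v_1^3)=e(jf^3i)$ is a permanent cycle.

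Let $R=\F_2$, and suppose that $e(2)\neq0$. The dual of the homology of the cofibre of $f$ has a basis in degrees $0,1,3,4$, joined in turn by $\Sq^1$, $\Sq^2$ and $\Sq^1$. It vanishes in degree $2$, which contradicts the relation $\Sq^1\Sq^2\Sq^1=\Sq^2\Sq^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
For $R=\BP$ and $p=2$, condition (b) follows from Lemma~\ref{lem:two}. In the other cases we use the low-degree $\Ext$ groups given in \cite[Chapters 3--5]{Rav86}.

Let $R=\F_2$. The class $h_3\in\pi_7\gr^8B$ lifts to $B^8$, since $\pi_6B^9=0$. The bottom class $\iota$ of $D_2\Sph^7=\Sigma^7\mathbf{RP}_7^\infty$ has order $2$. Lemma~\ref{lem:power} gives a class $w\in\Ext^{1,16}=\F_2\{h_4\}$, independent of $B$, with
\[
d_2w=e(2)\,h_3^2.
\]
For the synthetic sphere, the right-hand side is $h_0h_3^2\neq0$, so $w=h_4$. Hence $d_2h_4\neq0$ in $B$ implies that $2$ has filtration exactly one. By Lemma~\ref{lem:two}, so does $\eta$.

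Let $R=\BP$ with $p$ odd, and put $m=pq-2=2a$. Extend $\beta_1\in\pi_m\gr^{pq}B$ to a map $\bar y$ on $Y=\Sph^m/p$. It lifts to $B^{pq}$, because $\Ext^{s,t}=0$ for $s\geq3$ and $t-s\leq m$. The bottom class $\iota\in\pi_{pm}D_pY$ satisfies $\alpha_1\iota=0$, as Toda observed \cite{Tod}. Indeed, if $u$ generates $H_{m+1}(Y;\F_p)$, then $Q^au=0$, so the Nishida relations give
\[
P^1_*\,\beta Q^{a+1}u=\pm Q^a\beta u=\pm(\beta u)^p.
\]
The class $\beta Q^{a+1}u$ is integral, so it kills $\alpha_1\iota$ in the Atiyah--Hirzebruch spectral sequence.

Since $\gr^kB=0$ unless $q$ divides $k$, Lemma~\ref{lem:power} gives a class $w\in\Ext^{2,p^2q}=\F_p\{\beta_{p/p}\}$, independent of $B$, with
\[
d_{2p-1}w=\pm\, e(\alpha_1)\,\beta_1^p.
\]
For the synthetic sphere, the right-hand side is the nonzero target of the Toda differential, so $w\neq0$. Hence $d_{2p-1}\beta_{p/p}\neq0$ in $B$ implies $e(\alpha_1)\neq0$, which is condition (b).
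\end{proof}

\end{document}
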